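\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{geometry,amssymb,amsmath,amsthm}

\newtheorem{teor}{Theorem}[section]
\newtheorem{prop}[teor]{Proposition}
\newtheorem{lem}[teor]{Lemma}
\newtheorem*{teoA}{Theorem 1}
\newtheorem*{teoB}{Theorem 2}
\theoremstyle{definition}
\newtheorem{defi}[teor]{Definition}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Gys}{Gys}
\DeclareMathOperator{\ord}{ord}
\newcommand{\A}{\mathbb A}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cc}{\mathbf c}
\newcommand{\fl}{\mathfrak l}
\newcommand{\dR}{\mathrm{dR}}

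\begin{document}

\title[Shafarevich--Tate groups of anticyclotomic twists]{Finiteness of Shafarevich--Tate groups\\ for anticyclotomic twists of Hilbert modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a non-CM Hilbert newform with trivial character over a totally real field $F$, and let $\chi$ be an anticyclotomic Hecke character of a CM extension $K/F$. We prove that, if the central value of the $L$-function of $f$ twisted by $\chi$ is non-zero, then the direct sum over all primes of the corresponding discrete Selmer groups is finite. Thus the Bloch--Kato Selmer group vanishes at every prime and the full Shafarevich--Tate group is finite. There is no condition on the degree of $F$, on the infinity type of $\chi$ or on ramification. The proof replaces generalized Heegner cycles by restrictions to Shimura curves of a Tate class on a Picard modular surface. A parity obstruction, which occurs under the Heegner hypothesis in odd degree, is removed by means of a Koecher--Maass integral.
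\end{abstract}
\maketitle

\section{Introduction}

Let $F$ be a totally real field and let $f$ be a Hilbert newform over $F$ with trivial character and weights $k_v\geq 2$, without complex multiplication. Write $\pi$ for the associated representation of $\PGL_2(\A_F)$. Let $K/F$ be a CM extension and let $\chi$ be a character of $K^\times\A_F^\times\backslash\A_K^\times$, with archimedean components $(z/\bar z)^{j_v}$. For a large enough number field $E$ and a prime $\lambda$ of $E$, let $\rho_\lambda:G_F\to\GL_2(E_\lambda)$ be the Galois representation of $f$, normalized to have cyclotomic determinant. Our object is the representation
\[
V_{f,\chi,\lambda}:=\rho_\lambda|_{G_K}\otimes\chi_\lambda .
\]
Let $A_{f,\chi,\lambda}$ be its quotient by a stable lattice, and put
\[
L(f,\chi):=L(\tfrac12,\pi_K\otimes\chi),\qquad \Sel(K,f,\chi):=\bigoplus_\lambda H^1_f(K,A_{f,\chi,\lambda}).
\]
When $L(f,\chi)\neq0$, the conjectures of Bloch and Kato \cite{BK} predict that $\Sel(K,f,\chi)$ is finite. This amounts to two assertions: $H^1_f(K,V_{f,\chi,\lambda})=0$ for every $\lambda$, and the Shafarevich--Tate group, taken over all primes together, is finite.

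For $F=\Q$ and $|j|\geq k/2$, Castella and Hsieh \cite{CH} proved the first assertion under the Heegner hypothesis, at good ordinary primes that split in $K$. Magrone \cite{Ma} treats the generalized Heegner hypothesis for the same kind of primes. Castella and Do \cite{CD} reach the other choice of signs by means of diagonal cycles; see also \cite{Mar} for results in rank one at inert primes. For $\chi$ of finite order there is the level raising method of Bertolini and Darmon \cite{BD}. It was extended by Nekov\'a\v r \cite{Ne} and Tamiozzo \cite{Ta} in parallel weight two, and by Chida \cite{Ch} and Wang \cite{Wa} in higher weight under hypotheses on $\lambda$. Peng \cite{Pe}, building on \cite{LTXZZ}, deals with conjugate self-dual representations of any even rank, in minimal weight and at admissible primes.

\subsubsection*{Arbitrary infinity type and arbitrary primes}

Generalized Heegner cycles exist only when $|j_v|<k_v/2$. The arguments of \cite{CH} and \cite{Ma} leave this range by $p$-adic interpolation, which is where the conditions on $p$ come from. We construct instead geometric classes for the given $\chi$. They come from one Picard modular surface, whose cohomology contains $\chi$. Since the surface does not depend on $\lambda$, the errors in the Euler system argument vanish for almost all $\lambda$.

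The construction needs $f$ to occur on a definite unitary group in two variables for $K/F$. This is impossible if $[F:\Q]$ is odd and $\pi$ is a principal series at all finite places that do not split in $K$, as happens under the Heegner hypothesis. We get around this by base change, which requires a non-vanishing quadratic twist of an $L$-function of degree four.

\subsubsection*{Main results}

The first statement is Theorem \ref{main} below.

\begin{teoA}
If $L(f,\chi)\neq0$, then $\Sel(K,f,\chi)$ is finite. In particular, $H^1_f(K,V_{f,\chi,\lambda})=0$ for every prime $\lambda$, and $H^1_f(K,A_{f,\chi,\lambda})=0$ for all but finitely many $\lambda$.
\end{teoA}

The residue characteristic of $\lambda$ may be $2$, may divide the conductors of $f$ and $\chi$, and may be inert or ramified in $K$. For non-CM forms, Theorem 1 therefore contains \cite[Theorem 1]{Ma} with all of its auxiliary hypotheses removed. The second statement, Theorem \ref{overF} below, concerns $f$ itself. Here $A_{f,\lambda}$ is the quotient of $\rho_\lambda$ by a stable lattice.

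\begin{teoB}
If $L(\frac12,\pi)\neq0$, then $\bigoplus_\lambda H^1_f(F,A_{f,\lambda})$ is finite.
\end{teoB}

We do not compute the orders of these groups, and we prove nothing in analytic rank one or for CM forms.

Several ideas are taken from earlier work. The use of level raising is that of \cite{BD}. The use of supersingular Tate cycles on an odd unitary Shimura variety comes from \cite{LTXZZ} and \cite{XZ}. The passage from a central value to an endoscopic Gan--Gross--Prasad period by a seesaw is due to Peng \cite{Pe}, and the way we prescribe a local component follows Prasad \cite{Pr}. Limits over sequences of auxiliary primes were used by Sweeting \cite{Sw}. The link between Koecher--Maass series and quadratic twists goes back to B\"ocherer \cite{Bo}.

The paper is organized as follows. In \S\ref{twists} we find the quadratic twist and reduce to even degree. In \S\ref{period} we produce a non-zero period on a pair of definite unitary groups. In \S\ref{classes} we construct the cohomology classes. In \S\ref{selmer} we compute their residues and bound the Selmer groups.

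\subsubsection*{Notation}

For an algebraic group $G$ over $F$ we write $[G]=G(F)\backslash G(\A_F)$. We fix a complex conjugation $\cc\in G_F$ and denote by $\tilde K$ the Galois closure of $K$ over $\Q$. The field $E$ will be enlarged finitely many times. Given $\lambda\mid p$, we write $\cO$ for the ring of integers of $E_\lambda$, $\varpi$ for a uniformizer, $\rho=\rho_\lambda$, and $T$ for a $G_F$-stable lattice in $\rho$. We put $a_v=\tr\rho(\Fr_v)$, where $\Fr_v$ is an arithmetic Frobenius.

We use the following facts. The representation $\pi$ is tempered \cite{Bl}. Local-global compatibility holds at all places \cite{Ca,Sa,Sk}. The Zariski closure of the image of $\rho$ contains $\SL_2$, and for almost all $\lambda$ the residual image contains a conjugate of $\SL_2(\mathbb F_p)$ \cite{Di}, \cite[Appendix B]{Ne}. In particular, the theorems do not depend on the lattices. Conjugation by $\cc$ exchanges $\chi$ and $\chi^{-1}$, so these two characters have the same $L$-value and isomorphic Selmer groups.

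A \emph{constant} is an integer $c=c(\lambda)\geq0$ which is zero for almost all $\lambda$ and does not depend on the auxiliary prime $\fl$, the integer $n$ or the Selmer class introduced later. Its value may change from line to line. An element of $\cO$ is \emph{controlled} if its valuation is at most a constant. Finitely many auxiliary places of $F$ will have to be prime to $p$. One choice serves for almost all $\lambda$, and we make a second choice for the remaining ones.

\section{Quadratic twists and base change}\label{twists}

From now on we assume $L(f,\chi)\neq0$. This section shows that the same holds after a suitable real quadratic extension of $F$.

\subsection{Bessel periods}

Let $\Pi$ be the automorphic induction of $\pi_K\otimes\chi$ to $\GL_4(\A_F)$. It is tempered and $L(\frac12,\Pi)=L(f,\chi)$. Write $\eta_{F'}$ for the character of a quadratic extension $F'/F$. If $\chi^2\neq1$, then $\Pi$ is cuspidal, and it is symplectic because
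\[
L^S(s,\Pi,\wedge^2)=\zeta^S_F(s)\,L^S(s,\chi^2)\,L^S(s,\operatorname{Sym}^2\pi\otimes\eta_K).
\]
If $\chi^2=1$, then $\Pi$ is the sum of two distinct quadratic twists of $\pi$. In both cases $\Pi$ is the transfer of a generic cuspidal representation $\Sigma$ of $\SO_5=\operatorname{PGSp}_4$ \cite{GRS}. We work with its smooth vectors.

Let $\mathbf{MN}$ be the Siegel parabolic. We have $\mathbf M=\SO_3\times\mathbb G_m$, where $\mathbb G_m$ acts on $\mathbf N$ by scalars; let $a:\mathbf M\to\mathbb G_m$ be the projection. The Fourier coefficients $\varphi_x$ of $\varphi\in\Sigma$ along $\mathbf N$ are indexed by binary quadratic forms $x$. The non-degenerate $\mathbf M(F)$-orbits are classified by the discriminant algebra $F_x$. The stabilizer $\mathbf M_x$ has a torus $\mathbf T_x$ as identity component, and $a$ identifies $\mathbf M_x/\mathbf T_x$ with $\mu_2$. Put
\[
B_x(\varphi):=\int_{[\mathbf T_x]}\varphi_x(t)\,dt .
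\]
We need two known results.
\begin{itemize}
\item[(B1)] Let $x_0$ be the split form. Then $B_{x_0}$ is the central value of Novodvorsky's zeta integral for $L(s,\Pi)$, and it is non-zero on $\Sigma$ when $L(\frac12,\Pi)\neq0$ \cite{So,TB}.
\item[(B2)] If $F_x$ is a field and $B_x$ is non-zero on $\Sigma$, then $L(\frac12,\Pi\otimes\eta_{F_x})\neq0$ \cite[Theorem 1.1(1)]{FM}.
\end{itemize}

\subsection{An unramified computation}

Let $v$ be a finite place, with residue field of order $q$, at which all data are unramified, and let $\nu$ be an unramified unitary character of $F_v^\times$. By Sugano \cite{Su}, a spherical Bessel function of type $x_0$ for $\Sigma_v$ is determined by its value at $1$. Let $B_v$ be the one with value $1$, and set
\[
Z_v(s):=\int_{\mathbf M_{x_0}(F_v)\backslash\mathbf M(F_v)}B_v(m)\,\nu(a(m))\,|a(m)|^s\,dm,
\]
where the integral points have volume $1$. For $\operatorname{Re}s$ large, Sugano's formula shows that $\prod_vZ_v(s)$ converges absolutely and is non-zero.

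\begin{lem}\label{sugano}
Let $v$ be inert in $K$, and let $\beta^{\pm1}$ be the Satake parameters of $\pi_v$. With $u=\nu(\varpi_v)q^{-s-1}$,
\[
Z_v(s)=\frac{1+u/q}{(1+u)(1+\beta^2u)(1+\beta^{-2}u)}.
\]
\end{lem}

\begin{proof}
The support of $B_v$ on $\mathbf M(F_v)$ is contained in the double cosets of the usual elements $h(l,m)$ with $l,m\geq0$. We have $a(h(l,m))=\varpi_v^{l+m}$, and the double coset has volume $1$ if $m=0$ and $(q-1)q^{m-1}$ otherwise. Put $C(x,y)=\sum B_v(h(l,m))x^my^l$ and $r=1/q$. Then
\[
Z_v(s)=(1-r)\,C(q^2u,qu)+r\,C(0,qu).
\]
The Satake parameters of $\Pi_v$ are $\pm\beta^{\pm1}$. Put $b=\beta^2+\beta^{-2}$ and
\[
R=1+bu+u^2,\qquad P=(1+u)^2R,\qquad Q=1-rbu^2+r^2u^4 .
\]
Sugano's formula (see \cite[\S3.6]{Fu}) specializes to $C(0,qu)=(1-ru)^2/Q$ and
\[
PQ\cdot C(q^2u,qu)=(1+u)(1+ru^3)\Bigl(1-\frac{r(b-2)}{1-r}u-ru^2\Bigr)+2ru^2(1+u)R+(r^2u^2-2ru)P .
\]
Expanding gives
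\[
(1+u)RQ\cdot Z_v(s)=1+ru-rbu^2-r^2bu^3+r^2u^4+r^3u^5=(1+ru)Q.\qedhere
\]
\end{proof}

\subsection{The Koecher--Maass integral}

\begin{prop}\label{twist}
There is a totally real quadratic extension $F'/F$ with $L(\frac12,\Pi\otimes\eta_{F'})\neq0$.
\end{prop}

\begin{proof}
Suppose not. By (B2), $B_x=0$ whenever $F_x$ is a totally real field. By (B1), choose $\varphi_0$ with $B_{x_0}(\varphi_0)\neq0$. The function $m\mapsto B_{x_0}(m\varphi_0)$ on $\mathbf M_{x_0}(\A_F)$ factors through the compact group $[\mu_2]$, and it has a non-zero Fourier coefficient there. Extending the corresponding character, we get a unitary Hecke character $\nu$ such that
\[
B^\nu(\varphi):=\int_{[\mathbf M_{x_0}]}\varphi_{x_0}(m)\,\nu(a(m))\,dm
\]
is non-zero at $\varphi_0$. For $\varphi\in\Sigma$ consider
\[
Z(\varphi,s):=\int_{[\mathbf M]}\varphi(m)\,\nu(a(m))\,|a(m)|^s\,dm .
\]
Since cusp forms decrease rapidly on $[\mathbf M]$, this function is entire.

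Suppose that the $\SO_3$-component of $m$ lies in a Siegel set and has height $y$. Integration by parts along $\mathbf N$ and rapid decrease give
\[
\sum_x|\varphi_x(m)|\ll_A(1+y/|a(m)|)^C\,(y|a(m)|)^{-A}
\]
for every $A\geq0$, with $C$ independent of $A$. So for $\operatorname{Re}s$ large we may insert the Fourier expansion and unfold orbit by orbit.

Let $S$ be a finite set containing the real places, outside which all data are unramified. The orbit $\mathbf M_{x_0}(F_S)\backslash\mathbf M(F_S)$ is open in the space of forms over $F_S$. Let $g\geq0$ be a smooth function with compact support in it. Convolving $\varphi_0$ along $\mathbf N(F_S)$ with the inverse Fourier transform of $g$ gives $\varphi\in\Sigma$ with $\varphi_x(m)=g(x\cdot m_S)\varphi_{0,x}(m)$. Only forms $x$ split at $S$ contribute to $Z(\varphi,s)$. By our assumption, only the orbit of $x_0$ remains. Hence
\[
Z(\varphi,s)=Z^S(s)\int_{\mathbf M_{x_0}(F_S)\backslash\mathbf M(F_S)}g(x_0\cdot m)B^\nu(m\varphi_0)\,\nu(a(m))|a(m)|^s\,dm,\qquad Z^S:=\prod_{v\notin S}Z_v .
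\]
The integral is entire. It is non-zero at any given point if $g$ is concentrated near $x_0$. Therefore $Z^S$ extends to an entire function, for every large $S$.

Let $v\notin S$ be inert in $K$. By Lemma \ref{sugano} and temperedness, $Z_v$ vanishes at a point $s_v$ with $\operatorname{Re}s_v=-2$ and $0<\operatorname{Im}s_v\leq 2\pi/\log q_v$. As $Z^S=Z_vZ^{S\cup\{v\}}$, the function $Z^S$ vanishes there too. These points accumulate at $-2$, so $Z^S=0$. This is absurd.
\end{proof}

The base change of $f$ to $F'$ is again non-CM, and its central value twisted by $\chi\circ N_{KF'/K}$ is $L(\frac12,\Pi)L(\frac12,\Pi\otimes\eta_{F'})\neq0$. Restriction from $K$ to $KF'$ preserves Selmer groups. Its kernel is killed by $2$, hence is finite. So \emph{we may and do assume that $[F:\Q]$ is even.}

\section{A period on definite unitary groups}\label{period}

Let $D$ be the totally definite quaternion algebra over $F$ that is split at all finite places. Embed $K$ in $D$ and regard $D$, with its reduced norm, as a hermitian plane $\mathbf V$. Put
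\[
H=\mathrm U(\mathbf V),\qquad \bar H=\mathrm{PU}(\mathbf V)=D^\times/F^\times,\qquad G=\mathrm U(\mathbf V\oplus Ke),\quad (e,e)=1 .
\]
Let $\pi^D$ be the Jacquet--Langlands transfer of $\pi$ to $\bar H$. Fix an odd place $w\nmid p$ of $F$, split in $K$, at which $\pi$, $\chi$ and $\tilde K$ are unramified.

\subsection{A seesaw}

\begin{prop}\label{seesaw}
There are $\phi\in\pi^D$ and a form $\Phi$ in an irreducible automorphic representation of $G$ such that $\int_{[H]}\phi\,\Phi\neq0$ and the base change of $\Phi$ is $\chi\boxplus\sigma$ with $\sigma$ cuspidal on $\GL_2(\A_K)$. Moreover, we can arrange that the projective image of inertia at a place above $w$, in the Langlands parameter of $\sigma$, is dihedral of order $2m$ with $m\geq4$.
\end{prop}

\begin{proof}
Let $\pi_H$ be an irreducible constituent of the pull-back of $\pi^D$ to $[H]$. Its base change is $\pi_K$. Because $\chi$ is trivial on $\A_F^\times$, it can be used as the splitting character on $H$ and $G$ in the Weil representations attached to a skew-hermitian plane. Since $L(f,\chi)\neq0$, the Rallis inner product formula and local dichotomy \cite{HKS,Ya} give a skew-hermitian plane $\mathbf W$ such that the global theta lift of $\pi_H$ to $\mathrm U(\mathbf W)$ is non-zero. This lift is cuspidal, since $\pi_H$ is not a character. Let $\pi'$ be an irreducible constituent; $\pi'_w$ is a generic representation of $\GL_2(F_w)$.

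Let $\omega$ be the Weil representation of $\mathrm U(\mathbf W)\ltimes\mathbf H$ attached to the line $Ke$, where $\mathbf H$ is the Heisenberg group of $\mathbf W$. Up to twist, $\omega_w=C_c^\infty(F_w^2)$ contains the compact induction of the trivial character of the mirabolic subgroup. By the Kirillov model, $\pi'_w\otimes\omega_w$ therefore contains the Gelfand--Graev representation. It thus contains any given supercuspidal Bernstein block non-trivially. We take the block of the representation induced from a character $\theta$ of a ramified quadratic extension of $F_w$, with $\theta/\theta^{c}$ of order $m\geq4$ on the units.

Let $J_w\neq0$ be a vector of $\pi'_w\otimes\omega_w$ in this block. Complete it by a non-zero pure tensor away from $w$ to $\sum f_i\otimes\varphi_i\in\pi'\otimes\omega$, and put
\[
J(uh)=\sum_i f_i(h)\,\theta_{\varphi_i}(uh),\qquad u\in\mathbf H(\A_F),\ h\in \mathrm U(\mathbf W)(\A_F).
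\]
A Schwartz function is determined by its theta function on $\mathbf H(\A_F)$, so $J\neq0$. As $\mathbf H(F)\mathbf H(\A_F^w)$ is dense in $\mathbf H(\A_F)$, after a translation by $\mathbf H(\A_F^w)$ the restriction of $J$ to $[\mathrm U(\mathbf W)]$ is non-zero. This restriction is supercuspidal at $w$. Hence $\int f'f_i\,\theta_{\varphi_i}\neq0$ for some $i$ and some $f'$ in a cuspidal representation $\tau$ with $\tau_w$ in the dual block.

Write $f_i$ as a sum of theta lifts from $H$ and exchange the integrals. We find that a theta lift of $f'$ to $G$ has a non-zero period against a vector of $\pi_H$. Let $\Phi$ be an irreducible component of it with the same property. By the unramified theta correspondence its base change is $\chi\boxplus\sigma$, where $\sigma$ is a twist of the base change \cite{Ro} of $\tau$ or of its dual.
\end{proof}

\subsection{Integral structures}

Fix neat levels $\bar U\subset\bar H(\A_{F,f})$ and $U\subset G(\A_{F,f})$ for $\phi$ and $\Phi$, such that $U_H:=U\cap H(\A_{F,f})$ maps into $\bar U$. Let $S$ be a finite set of places containing those ramified in $K/\Q$. We require that outside $S$ these levels are the hyperspecial subgroups defined by a self-dual lattice of $\mathbf V$ and by $e$. Let $\bar\cS$, $\cS$, $\cS_H$ be the three finite double coset spaces.

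We regard $\phi$ and $\Phi$ as algebraic modular forms with values in algebraic representations $L_2^\vee$ of $\bar H$ and $L_3$ of $G$. We can choose them, and an $H$-equivariant map $j:L_3\to L_2$, defined over $E$ and such that
\[
\mathcal P:=\sum_{h\in\cS_H}\langle\phi(h),j\Phi(h)\rangle\in E^\times .
\]
Fix $\cO_E$-lattices stable under the levels, and scale $\phi,\Phi,j$ so that their $\lambda$-adic avatars are integral for all $\lambda$. Then $\mathcal P$ is controlled.

\subsection{Satake parameters at inert places}

Let $\rho_\sigma$ be the $\lambda$-adic representation of $G_K$ attached to $\sigma$. It is irreducible and conjugate self-dual, so its projectivization extends to $r:G_F\to\PGL_2(\overline\Q_p)$ \cite[\S2.1]{CHT}. At an inert place $\fl\notin S$ prime to $p$, the Satake parameters of $\chi\boxplus\sigma$ are $1,\alpha,\alpha^{-1}$. Put
\[
e_\fl:=\alpha+\alpha^{-1}-2\in\cO,\qquad x(g):=\frac{\tr^2r(g)}{\det r(g)},\qquad y(g):=x(g)(x(g)-4).
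\]
The eigenvalues of $r(\Fr_\fl)^2$ have ratio $\alpha^2$, so $x(\Fr_\fl)=2\pm(\alpha+\alpha^{-1})$. Thus
\begin{equation}\label{ey}
y(\Fr_\fl)=e_\fl(e_\fl+4).
\end{equation}

\begin{lem}\label{generic}
For every $g\in G_F$ there is an element $\delta$ of the inertia group $I_w$ such that $y(g\delta)$ is controlled, with a constant independent of $g$.
\end{lem}

\begin{proof}
We may assume that $r$ is integral. Work over $\overline\Q_p$ or, if $p\nmid 2m$, over $\overline{\mathbb F}_p$. In a suitable basis $r(I_w)$ contains an antidiagonal matrix and all $\operatorname{diag}(\zeta,1)$ with $\zeta^m=1$. Multiplying $g$ by the former if necessary, we may assume that the diagonal entries $a,d$ of $r(g)$ are not both zero. Then $x(g\delta)=(a\zeta+d)^2/(\zeta\det r(g))$ equals $0$ for at most one $\zeta$, and $4$ for at most two. So $y(g\delta)\neq0$ for some $\delta$. This gives a unit when $p\nmid2m$, and a uniform bound in general because $G_F$ is compact.
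\end{proof}

\section{Cohomology classes on Shimura curves}\label{classes}

Here we attach to each suitable inert place a Shimura curve and a class in its cohomology. Fix a real place $\infty_1$ of $F$ and an embedding of $K$ above it. On every Shimura variety below, $\cL_2$ and $\cL_3$ denote the $\cO$-local systems given by our lattices. A bar denotes base change to an algebraic closure.

\begin{defi}
A place $\fl$ of $F$ of degree one, with odd residue characteristic $\ell$, is \textbf{admissible} if $\ell$ is prime to $p$, to $S$ and to the auxiliary places, and $\Fr_\fl$ acts on $\tilde K$ as $\cc$. It is \textbf{$n$-admissible} if in addition $\rho(\Fr_\fl)\equiv\rho(\cc)\bmod\varpi^n$, for a chosen place of $\overline F$ above $\fl$.
\end{defi}

An admissible place is inert in $K$, and $\chi_\lambda$ is trivial on $G_{K_\fl}$. If it is $n$-admissible, then $\ell+1\equiv a_\fl\equiv0\bmod\varpi^n$. We write $\breve\cO=W(\overline{\mathbb F}_\ell)$ and $\breve F=\breve\cO[1/\ell]$.

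\subsection{The Picard surface}

Let $G'$ be the unitary group of signature $(2,1)$ at $\infty_1$ that agrees with $G$ at all other places; it exists because the rank is odd. Let $Y/K$ be its Shimura surface of level $U$. It is smooth and projective.

Given an admissible $\fl$, choose a totally positive $t\in F$ which is a uniformizer at $\fl$ and a unit at the other places above $\ell$. Let $\mathbf V'$ be the hermitian plane which is indefinite at $\infty_1$, anisotropic at $\fl$, and elsewhere equal to $\mathbf V$ with its form multiplied by $t$. The space $\mathbf V'\oplus\langle t\rangle$ has a self-dual lattice at $\fl$, and its unitary group is $G'$. The group $\mathrm{PU}(\mathbf V')$ is $B^\times/F^\times$, where $B$ is obtained from $D$ by switching the invariants at $\infty_1$ and $\fl$. We get maps
\[
Y\xleftarrow{\ i\ }Z\xrightarrow{\ \mathrm{pr}\ }X_K .
\]
Here $Z$ is the Shimura curve of $\mathrm U(\mathbf V')$ with the level induced from $Y$, so $i$ is a Kudla--Rapoport divisor. The curve $X/F$ is the Shimura curve of $B^\times/F^\times$, of level $\bar U$ away from $\fl$ and with level the image of $\cO_{B_\fl}^\times$ at $\fl$. The map $\mathrm{pr}$ is finite \'etale. The curves depend on $\fl$, but $Y$ does not.

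We recall what is known about $Y$.
\begin{itemize}
\item[(Y1)] The Hecke eigensystems in $H^0$ and $H^1$ of $(\overline Y,\cL_3[1/p])$ have base change a sum of characters. The eigenspace for the eigensystem of $\Phi$ in $H^2(\overline Y,\cL_3(1))[1/p]$ is a direct sum of copies of $\chi_\lambda^{-1}$ and $\rho_\sigma^\vee$ \cite{Ro,BR}. (With the opposite sign convention one gets their duals; we then exchange the names of $\chi$ and $\chi^{-1}$.)
\item[(Y2)] The surface has a smooth projective model $\mathcal Y$ at $\fl$. Its supersingular locus is a union of immersed Fermat curves $C_g$ of degree $\ell+1$, indexed by $g\in\cS$ and defined over $\mathbb F_{\ell^2}$. The indexing is compatible with Hecke translations and with change of level away from $\ell$. In the uniformizing space each curve has self-intersection $(\ell+1)(1-2\ell)$. It meets transversally, once each, the $\ell(\ell^3+1)$ curves indexed by the neighbouring self-dual lattices, and no others \cite{Vo,XZ}, \cite[\S4]{LTXZZ}.
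\item[(Y3)] The curve $Z$ has a flat model over $\breve\cO$, finite over $\mathcal Y$, whose special fibre is $\sum_{h\in\cS_H}C_h$ with all multiplicities equal to $1$. This is the case of valuation one of \cite[Theorem 0.2]{Te}, combined with the uniformization of special divisors \cite[\S13]{LZ}.
\end{itemize}

By (Y2) the sheaf $\cL_3$ is constant on each $C_g$, so $\Phi$ has a cycle class $\Gys\Phi\in H^2(\overline Y,\cL_3(1))$. This class has the Hecke eigenvalues of $\Phi$ and is fixed by the Frobenius of $K_\fl$. The operator summing over neighbouring lattices acts on $\Phi$ by $\ell^2(\alpha+\alpha^{-1})+\ell-1$. Adding the self-intersection, we find
\begin{equation}\label{degree}
\deg\bigl(\Gys\Phi|_{C_g}\bigr)=\ell^2e_\fl\,\Phi(g).
\end{equation}

Let $v\mid p$, let $N/K_v$ be smooth and proper, and let $\mathcal F$ be a de Rham local system on $N$. Our local systems are de Rham by \cite[Theorem 1.2]{LiuZhu}. The Poincar\'e lemma and \cite[Proposition 6.16]{Sc} give
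\[
H^2(N_{\text{pro\'et}},\mathcal F\otimes\mathbb B_\dR)=H^2_\dR(N,D_\dR\mathcal F)\oplus H^1_\dR(N,D_\dR\mathcal F)\cdot\log\chi_{\mathrm{cyc}} .
\]
Call a class in $H^2(N,\mathcal F)$ \emph{de Rham} if its component in the second summand is zero. This property is preserved by pull-backs, by maps of coefficients and by traces of finite \'etale maps. For a class that vanishes on $\overline N$, it says that the associated element of $H^1(K_v,H^1(\overline N,\mathcal F)[1/p])$ lies in $H^1_g$.

\begin{lem}\label{xi}
If $\fl$ is admissible and $e_\fl\neq0$, there is $\xi\in H^2(Y,\cL_3(1)\otimes\chi_\lambda)$ which is de Rham at all $v\mid p$, extends to $\mathcal Y_{\breve\cO}$, and restricts on $\overline Y$ to a controlled multiple of $\Gys\Phi$.
\end{lem}

\begin{proof}
As $e_\fl\neq0$, the Frobenius of $K_\fl$ has no fixed vector in $\rho_\sigma^\vee$. By (Y1), $G_K$ acts on $\Gys\Phi$ through $\chi_\lambda^{-1}$ modulo torsion. Comparison with Betti cohomology shows that one non-zero integer kills the torsion in $H^*(\overline Y,\cL_3)$ for all $\lambda$. So a controlled multiple $\bar\xi$ of $\Gys\Phi$ is an invariant element of $H^2(\overline Y,\cL_3(1)\otimes\chi_\lambda)$.

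By (Y1) again, there is a Hecke operator $t_0$ with coefficients in $\cO_E$ that kills $H^0$ and $H^1$ integrally and acts on $\Phi$ by a non-zero scalar. In the Hochschild--Serre spectral sequence, $t_0^2\bar\xi$ survives and lifts to a class $\xi'$ on $Y$. Put $\xi=t_0\xi'$. The obstructions to being de Rham and to extending over $\breve\cO$ lie in $H^1_\dR$ and in $H^1$ of the special fibre. Both groups are killed by $t_0$.
\end{proof}

\subsection{The Shimura curve}

Let $M$ be the quotient of $H^1(\overline X,\cL_2(1))$ by its torsion, and let $W$ be the Atkin--Lehner involution of $X$ at $\fl$.
\begin{itemize}
\item[(X1)] The representation $M[1/p]$ is a sum of Galois representations of Hilbert newforms with the weights of $f$ and with $\bar U_p$-fixed vectors. For almost all $v$ we have $\Fr_v^2-T_v\Fr_v+Nv=0$ on $M$ \cite{Ca}.
\item[(X2)] The curve has a regular semistable model $\mathcal X$ over $\breve\cO$, uniformized by the Drinfeld half plane. The components of the special fibre are projective lines indexed by $\bar\cS\times\Z/2$, compatibly with Hecke translations and with change of level away from $\fl$. The dual graph is the bipartite graph of $T_\fl$. Both $\Fr_\fl$ and $W$ act on it, at every level, by the involution that exchanges the two copies of $\bar\cS$ (\v Cerednik--Drinfeld; see \cite{Va}).
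\end{itemize}

There is an operator $t_1$, independent of $\fl$, which kills $H^2(\overline X,\cL_2)$ and acts on $\phi$ by a controlled scalar. Also, the torsion of $H^1(\overline X,\cL_2)$ is killed by $\varpi^c$. Indeed, if $L_2$ is trivial there is no torsion, and we take $t_1=T_v-Nv-1$ with $v$ trivial in a suitable narrow ray class group. Otherwise, by strong approximation, the monodromy of $\cL_2$ on each component contains the image in $\bar U_p$ of the elements of reduced norm $1$. The coinvariants of this group on the lattice, and its invariants on the associated divisible module, are finite and vanish for almost all $\lambda$. So $t_1$ can be taken to be an integer.

With $\xi$ as in Lemma \ref{xi}, put
\[
\eta:=t_1\,\mathrm{pr}_*(j\,i^*\xi),\qquad \eta^\pm:=(1\pm W)\eta\ \in H^2(X_K,\cL_2(1)\otimes\chi_\lambda).
\]
These classes vanish on $\overline X$, so they define
\[
\kappa^\pm\in H^1(K,M\otimes\chi_\lambda).
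\]
The classes $\kappa^\pm$ lie in $H^1_g$ at all $v\mid p$. They are unramified outside $S$, $p$ and $\fl$, because at the other places $M\otimes\chi_\lambda$ is torsion-free, unramified and pure of weight $-1$.

\section{Reciprocity law and Selmer groups}\label{selmer}

We now show that the ramification of $\kappa^\pm$ at $\fl$ is measured by $\mathcal P$, and we deduce the main theorems.

\subsection{Reciprocity law}

Taking degrees on components identifies $\mathcal C:=H^2(\mathcal X,\cL_2(1))$ with the module of pairs $(z_0,z_1)$ of integral $L_2$-valued algebraic modular forms on $\bar\cS$.

\begin{teor}\label{rec}
The restriction of $\eta$ to $X_{\breve F}$ extends to a class $(z_0,z_1)\in\mathcal C$ such that, up to exchanging the labels,
\[
z_1=0,\qquad \langle\phi,z_0\rangle=b\,e_\fl\,\mathcal P
\]
with $b$ controlled.
\end{teor}

\begin{proof}
By (Y3), each $h\in\cS_H$ defines a valuation on a component of $Z_{\breve F}$ for which $\ell$ is a uniformizer. Its centre on $\mathcal X$ is not a node, so it lies on exactly one component of the special fibre. This defines a map
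\[
\mathrm{sp}:\cS_H\longrightarrow\bar\cS\times\Z/2 .
\]
We claim that its first component is the natural map and that its second is constant.

Pass to the limit over the levels away from $\ell$. Then $\mathrm{sp}$ is $H(\A_{F,f}^\ell)$-equivariant. By weak approximation its source is a single orbit. The stabilizer of the base point is $\Gamma=H(F)\cap U_{H,\ell}$, which is dense in $U_{H,\ell}$. So the second component is constant. Let $g=(g^\ell,g_\ell)\in\bar H(\A_{F,f})$ represent the image of the base point. For $\gamma\in\Gamma$ there is $\gamma'\in\bar H(F)$ with
\[
g^\ell\gamma=\gamma'g^\ell,\qquad \gamma'g_\ell\bar U_\ell=g_\ell\bar U_\ell .
\]
The image of $\Gamma$ is Zariski dense in the adjoint group $\bar H$. Hence the first system of equations has a unique solution, which is then rational, and we may assume $g^\ell=1$. Now $g_\ell\bar U_\ell$ is fixed by $\Gamma$, hence by $\prod_{v\mid\ell}\SL_2(\cO_{F_v})$. So $g_\ell\in\bar U_\ell$, and the claim follows.

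Choose a regular proper model $\mathcal Z$ of $Z_{\breve F}$ that maps to $\mathcal X$ and to the model in (Y3). The map $j$ of local systems extends over $\mathcal Z$ by normality. Pull back the extension of $\xi$ to $\mathcal Z$, apply $j$, push forward to $\mathcal X$ and apply $t_1$. This extends $\eta$. By the projection formula, the degree of the push-forward on a component of $\mathcal X$ is the degree on the inverse image of that component in $\mathcal Z$. Curves contracted in $\mathcal Y$ contribute nothing. The other curves are the $C_h$, and $C_h$ occurs, with multiplicity one, only in the inverse image of $\mathrm{sp}(h)$. The theorem follows from the claim and \eqref{degree}.
\end{proof}

\subsection{Classes with prescribed ramification}

The next lemma is a quantitative form of the theorem of Boston, Lenstra and Ribet \cite{BLR}. It replaces multiplicity one results modulo $\varpi^n$.

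\begin{lem}\label{blr}
There is a controlled $d\in\cO$ with the following property. Let $\mu:M\to\cO/\varpi^n$ be a linear map with $\mu\circ T_v=a_v\mu$ for almost all $v$. Then there are $G_F$-equivariant maps $\psi_1,\psi_2:M\to T/\varpi^n$ and linear forms $b_1^*,b_2^*$ on $T$ such that $b_1^*\psi_1+b_2^*\psi_2=d^2\mu$.
\end{lem}

\begin{proof}
For $g\in G_F$ put $\bar g=\det\rho(g)\,g^{-1}$. Let $R$ be the quotient of $\cO[G_F]$ by the relations $g+\bar g=\tr\rho(g)$. By (X1) and the Chebotarev theorem, $R$ acts on the finite module $M/(\varpi^n,T_v-a_v)$, through which $\mu$ factors. The bar extends to an anti-involution of $R$ with $x+\bar x=\tr\rho(x)$ and $x\bar x=\det\rho(x)$.

Let $J$ be the kernel of $\rho$ on $R$. For $x\in J$ and $y\in R$, both $x$ and $xy$ have trace zero, so $xy=\bar yx$. Computing $xyz$ in two ways gives $(\bar y\bar z-\bar z\bar y)x=0$. Thus commutators kill $J$. Choose $y,z$ such that $d:=\det\rho(yz-zy)$ is non-zero, and is a unit when $\rho$ is residually absolutely irreducible. Then $dJ=0$. The images of $1,y,z,yz$ in $M_2(\cO)$ have determinant $\pm d$ with respect to the standard basis, so $\rho(R)\supset dM_2(\cO)$.

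Fix a basis $b_1,b_2$ of $T$, with dual basis $b_i^*$, and let $e_{ik}\in R$ lift $d$ times the elementary matrices. Put $\psi_i(x)=\sum_k\mu(d\,e_{ik}x)\,b_k$. In $R$ we have $d\,e_{ik}g=\sum_l\rho(g)_{kl}\,d\,e_{il}$ and $d(e_{11}+e_{22})=d^2$. These identities give the two assertions.
\end{proof}

\begin{prop}\label{ram}
Let $\fl$ be $n$-admissible, with $e_\fl$ controlled and $n$ larger than a constant. There are $G_F$-equivariant maps $\psi^\pm:M\to T/\varpi^n$ such that the values of the two classes
\[
c^\pm_\fl:=\psi^\pm(\kappa^\pm)\in H^1(K,T/\varpi^n\otimes\chi_\lambda)
\]
on a generator of tame inertia at $\fl$ span a submodule containing $\varpi^c(T/\varpi^n)$.
\end{prop}

\begin{proof}
Let $\mathcal G$ be the dual graph of $\mathcal X$. Localization and duality on the regular scheme $\mathcal X$ give an exact sequence
\[
\mathcal C\xrightarrow{\ \Delta\ }\mathcal C\longrightarrow H^2(X_{\breve F},\cL_2(1))\longrightarrow H_1(\mathcal G,\cL_2)(-1),
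\]
where $\Delta$ is the intersection matrix:
\[
\Delta(z_0,z_1)=\bigl(T_\fl z_1-(\ell+1)z_0,\ T_\fl z_0-(\ell+1)z_1\bigr).
\]
By (X2), $\Theta:=W\Fr_\fl$ acts trivially on $\mathcal C$ and by $\ell^{-1}$ on the last term. So $\ell\Theta-1$ maps $H^2(X_{\breve F},\cL_2(1))$ to $\operatorname{coker}\Delta$, on which it acts by $\ell-1\equiv-2$. Since $\fl$ is $n$-admissible, $(z_0,z_1)\mapsto\langle\phi,z_0\rangle\bmod\varpi^n$ vanishes on the image of $\Delta$. The composite of these two maps is a functional on $H^2(X_{\breve F},\cL_2(1))$ with the Hecke eigenvalues of $f$. By Theorem \ref{rec}, its value on each of $\eta^+$ and $\eta^-$ is $-2b\,e_\fl\mathcal P$.

Restrict this functional to $H^1(I_\fl,H^1(\overline X,\cL_2(1)))$. Evaluation at a generator $\tau$ of tame inertia identifies this group with the inertia coinvariants of $H^1(\overline X,\cL_2(1))$. After multiplying by $\varpi^c$ to kill torsion, we get $\mu$ as in Lemma \ref{blr}, and both $\mu(\kappa^\pm(\tau))$ have valuation at most a constant. For each sign, one of $\psi_1,\psi_2$ therefore sends $\kappa^\pm(\tau)$ to a vector $u^\pm\in T/\varpi^n$ not divisible by $\varpi^{c+1}$. Call this map $\psi^\pm$.

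On $\mathcal C$ we have $\Fr_\fl=W$, so $\Fr_\fl$ acts by $\pm1$ on the restriction of $\kappa^\pm$ to $I_\fl$. It acts on tame inertia by $\ell\equiv-1$. Hence $\rho(\cc)u^\pm=\mp u^\pm$. The two eigenlines of $\rho(\cc)$ in $T$ span a lattice containing $2T$, and $2u^+,2u^-$ lie in their respective images. The result follows.
\end{proof}

\subsection{Local conditions at $p$}

We control the classes at $p$ only in the limit over the auxiliary prime. This is enough, and it introduces no error term.

\begin{lem}\label{limit}
Let $\fl_n$ be a sequence of $n$-admissible places as in Proposition \ref{ram}. After passing to a subsequence, for each $v\mid p$ and each sign, the localizations at $v$ of the $c^\pm_{\fl_n}$ converge to an element of $H^1_f(K_v,T\otimes\chi_\lambda)$.
\end{lem}

\begin{proof}
The groups $H^1(K_v,T/\varpi^k\otimes\chi_\lambda)$ are finite, so a subsequence converges. The limit is the class of an extension $N$ of $\cO$ by $T\otimes\chi_\lambda$. Let $N_n$ be the extension of $\cO$ by $M\otimes\chi_\lambda$ defined by the class $\kappa^\pm$ for $\fl_n$. For each $k$, the module $N/p^k$ is a quotient of $N_n\oplus(T\otimes\chi_\lambda)$ for large $n$.

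The $N_n[1/p]$ are de Rham, with Hodge--Tate weights independent of $n$. By (X1) and local-global compatibility, only finitely many inertial types at $v$ occur in the modules $M$. So all $N_n[1/p]$ and $V_{f,\chi,\lambda}$ become semistable over one finite extension of $K_v$. Tong Liu's theorem \cite{Liu} says that a $\Z_p$-representation is semistable if its reductions modulo all $p^k$ are quotients of lattices in semistable representations with weights in a fixed interval. Thus $N[1/p]$ is potentially semistable, and the limit lies in $H^1_g$. Finally $H^1_g=H^1_f$, because $D_{\mathrm{cris}}(V_{f,\chi^{-1},\lambda})^{\varphi=1}=0$ by temperedness.
\end{proof}

\subsection{Results on Selmer groups}

\begin{teor}\label{main}
If $L(f,\chi)\neq0$, then $\Sel(K,f,\chi)$ is finite.
\end{teor}

\begin{proof}
Let $A=A_{f,\chi^{-1},\lambda}$ be the Cartier dual of $T\otimes\chi_\lambda$. The group $H^1_f(K,A)$ is cofinitely generated, so it suffices to show that it is killed by $\varpi^c$ for a constant $c$. Take a class in it, represented by a cocycle $s$ with values in $A[\varpi^k]$. Let $L$ be the Galois extension of $F$ generated by $\tilde K$ and the fields cut out by $\rho$ and $\chi_\lambda$.

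\emph{Step 1. For all $h\in G_L$,}
\begin{equation}\label{key}
\varpi^c\bigl(s(\cc h\cc)+s(h)\bigr)=0 .
\end{equation}
Choose $\delta\in I_w$ as in Lemma \ref{generic} for $g=\cc h$, and put $\gamma=\cc h\delta$. Both $L$ and $s$ are unramified above $w$. So $\gamma$ acts on $L$ as $\cc$, and $s(\gamma^2)=s(\cc h\cc)+s(h)$. By the Chebotarev theorem, for each $n$ there is a place $\fl_n$ of degree one with Frobenius as close to $\gamma$ as we like. It is then $n$-admissible, $e_{\fl_n}$ is controlled by \eqref{ey}, and $s(\Fr_{\fl_n}^2)=s(\gamma^2)$. Pass to a subsequence as in Lemma \ref{limit}.

Regard $s$ as a class with values in $A[\varpi^n]$. By global reciprocity, its local Tate pairings with $c^\pm_{\fl_n}$ add up to zero. For large $n$ all terms away from $\fl_n$ vanish, for the following reasons.
\begin{itemize}
\item Outside $S$, $p$ and $\fl_n$, both classes are unramified.
\item At a place $v\nmid p$ above $S$, we have $H^1(K_v,V_{f,\chi^{-1},\lambda})=0$ by temperedness. So $s$ is trivial in $H^1(K_v,A)$, hence in $H^1(K_v,A[\varpi^n])$ for large $n$.
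\item At $v\mid p$, the pairing depends only on $c^\pm_{\fl_n}$ modulo $\varpi^k$. By Lemma \ref{limit} this reduction eventually comes from $H^1_f(K_v,T\otimes\chi_\lambda)$, which annihilates $H^1_f(K_v,A)$ \cite[Proposition 3.8]{BK}.
\end{itemize}
So the term at $\fl_n$ vanishes too. Up to a unit, it is the pairing of $s(\Fr^2_{\fl_n})$ with the value of $c^\pm_{\fl_n}$ on a generator of tame inertia. Proposition \ref{ram} gives \eqref{key}.

\emph{Step 2. The restriction of $s$ to $G_L$ is killed by $\varpi^c$.} This restriction is a $G_K$-equivariant homomorphism. Let $A_0$ be the $\cO$-span of $\varpi^cs(G_L)$, with $c$ as in \eqref{key}. Comparing \eqref{key} for $h$ and for $ghg^{-1}$ gives
\[
(g-\cc g\cc)A_0=0\qquad\text{for all } g\in G_K .
\]
Choose $g$ in the commutator subgroup of $G_K$ such that $\rho(g)$ does not commute with $\rho(\cc)$. For almost all $\lambda$ we can do so modulo $\varpi$. The annihilator of $A_0$ in the order $\cO[\rho(G_K)]$ of $M_2(E_\lambda)$ is then a non-zero two-sided ideal, and it contains a power of $\varpi$ that does not depend on $s$. For almost all $\lambda$ the order is $M_2(\cO)$ and the ideal is non-zero modulo $\varpi$, so it is the unit ideal.

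\emph{Step 3. The group $H^1(\Gal(L/K),A)$ is killed by $\varpi^c$.} The Lie algebra of $\Gal(L/K)$ is reductive and acts irreducibly and non-trivially on $V_{f,\chi^{-1},\lambda}$. So the cohomology of this representation vanishes in all degrees, and $H^1(\Gal(L/K),A)$ is finite. For almost all $\lambda$, the closed commutator subgroup of $\Gal(L/\tilde K)$ contains an element reducing to $-1$ under $\rho$. The limit of its $p^i$-th powers is central and acts on $A$ by $-1$. For such $\lambda$ with $p$ odd, the group is zero.

The theorem follows from Steps 2 and 3 by inflation-restriction.
\end{proof}

\begin{teor}\label{overF}
Let $F$ be any totally real field. If $L(\frac12,\pi)\neq0$, then $\bigoplus_\lambda H^1_f(F,A_{f,\lambda})$ is finite.
\end{teor}

\begin{proof}
By \cite[Theorem B]{FH}, a class of quadratic twists of $\pi$ defined by finitely many local conditions, with root number $+1$, contains infinitely many twists with non-zero central value. Apply this first to quadratic extensions split at the real places and at the places where $\pi$ ramifies. This lets us assume that $[F:\Q]$ is even. For a CM extension $K$ split at the ramified places, the root number of $\pi\otimes\eta_K$ is then $(-1)^{[F:\Q]}=1$. So $K$ can be chosen with $L(\frac12,\pi_K)\neq0$. Now apply Theorem \ref{main} with $\chi=1$, and use that restriction along a quadratic extension has finite kernel on Selmer groups.
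\end{proof}

\begin{thebibliography}{LTXZZ}

\bibitem[BD]{BD} M. Bertolini, H. Darmon, \emph{Iwasawa's main conjecture for elliptic curves over anticyclotomic $\Z_p$-extensions}, Ann. of Math. 162 (2005).
\bibitem[Bl]{Bl} D. Blasius, \emph{Hilbert modular forms and the Ramanujan conjecture}, in Noncommutative geometry and number theory, Vieweg, 2006.
\bibitem[BR]{BR} D. Blasius, J. Rogawski, \emph{Tate classes and arithmetic quotients of the two-ball}, in The zeta functions of Picard modular surfaces, Montr\'eal, 1992; \emph{Motives for Hilbert modular forms}, Invent. Math. 114 (1993).
\bibitem[BK]{BK} S. Bloch, K. Kato, \emph{$L$-functions and Tamagawa numbers of motives}, in The Grothendieck Festschrift I, 1990.
\bibitem[Bo]{Bo} S. B\"ocherer, \emph{Bemerkungen \"uber die Dirichletreihen von Koecher und Maass}, Mathematica Gottingensis 68 (1986).
\bibitem[BLR]{BLR} N. Boston, H. Lenstra, K. Ribet, \emph{Quotients of group rings arising from two-dimensional representations}, C. R. Acad. Sci. Paris 312 (1991).
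\bibitem[Ca]{Ca} H. Carayol, \emph{Sur les repr\'esentations $\ell$-adiques associ\'ees aux formes modulaires de Hilbert}, Ann. Sci. \'ENS 19 (1986).
\bibitem[CD]{CD} F. Castella, K. T. Do, \emph{Diagonal cycles and anticyclotomic Iwasawa theory of modular forms}, arXiv:2303.06751.
\bibitem[CH]{CH} F. Castella, M.-L. Hsieh, \emph{Heegner cycles and $p$-adic $L$-functions}, Math. Ann. 370 (2018).
\bibitem[Ch]{Ch} M. Chida, \emph{Selmer groups and central values of $L$-functions for modular forms}, Ann. Inst. Fourier 67 (2017).
\bibitem[CHT]{CHT} L. Clozel, M. Harris, R. Taylor, \emph{Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations}, Publ. Math. IH\'ES 108 (2008).
\bibitem[Di]{Di} M. Dimitrov, \emph{Galois representations modulo $p$ and cohomology of Hilbert modular varieties}, Ann. Sci. \'ENS 38 (2005).
\bibitem[FH]{FH} S. Friedberg, J. Hoffstein, \emph{Nonvanishing theorems for automorphic $L$-functions on $\GL(2)$}, Ann. of Math. 142 (1995).
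\bibitem[Fu]{Fu} M. Furusawa, \emph{On $L$-functions for $\mathrm{GSp}(4)\times\GL(2)$ and their special values}, J. reine angew. Math. 438 (1993).
\bibitem[FM]{FM} M. Furusawa, K. Morimoto, \emph{On the Gross--Prasad conjecture with its refinement for $(\SO(5),\SO(2))$ and the generalized B\"ocherer conjecture}, arXiv:2205.09503.
\bibitem[GRS]{GRS} D. Ginzburg, S. Rallis, D. Soudry, \emph{The descent map from automorphic representations of $\GL(n)$ to classical groups}, World Scientific, 2011.
\bibitem[HKS]{HKS} M. Harris, S. Kudla, W. Sweet, \emph{Theta dichotomy for unitary groups}, J. Amer. Math. Soc. 9 (1996).
\bibitem[LZ]{LZ} C. Li, W. Zhang, \emph{Kudla--Rapoport cycles and derivatives of local densities}, J. Amer. Math. Soc. 35 (2022).
\bibitem[LiuZ]{LiuZhu} R. Liu, X. Zhu, \emph{Rigidity and a Riemann--Hilbert correspondence for $p$-adic local systems}, Invent. Math. 207 (2017).
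\bibitem[Liu]{Liu} T. Liu, \emph{Torsion $p$-adic Galois representations and a conjecture of Fontaine}, Ann. Sci. \'ENS 40 (2007).
\bibitem[LTXZZ]{LTXZZ} Y. Liu, Y. Tian, L. Xiao, W. Zhang, X. Zhu, \emph{On the Beilinson--Bloch--Kato conjecture for Rankin--Selberg motives}, Invent. Math. 228 (2022).
\bibitem[Ma]{Ma} P. Magrone, \emph{Generalized Heegner cycles and $p$-adic $L$-functions in a quaternionic setting}, arXiv:2008.13500.
\bibitem[Mar]{Mar} L. Marannino, \emph{Diagonal cycles and anticyclotomic twists of modular forms at inert primes}, arXiv:2507.22755.
\bibitem[Ne]{Ne} J. Nekov\'a\v r, \emph{Level raising and anticyclotomic Selmer groups for Hilbert modular forms of weight two}, Canad. J. Math. 64 (2012).
\bibitem[Pe]{Pe} H. Peng, \emph{On the Beilinson--Bloch--Kato conjecture for polarized motives}, arXiv:2509.18615.
\bibitem[Pr]{Pr} D. Prasad, \emph{Relating invariant linear form and local epsilon factors via global methods}, Duke Math. J. 138 (2007).
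\bibitem[Ro]{Ro} J. Rogawski, \emph{Automorphic representations of unitary groups in three variables}, Ann. of Math. Studies 123, 1990.
\bibitem[Sa]{Sa} T. Saito, \emph{Hilbert modular forms and $p$-adic Hodge theory}, Compos. Math. 145 (2009).
\bibitem[Sc]{Sc} P. Scholze, \emph{$p$-adic Hodge theory for rigid-analytic varieties}, Forum Math. Pi 1 (2013).
\bibitem[Sk]{Sk} C. Skinner, \emph{A note on the $p$-adic Galois representations attached to Hilbert modular forms}, Doc. Math. 14 (2009).
\bibitem[So]{So} D. Soudry, \emph{Rankin--Selberg convolutions for $\SO_{2l+1}\times\GL_n$: local theory}, Mem. Amer. Math. Soc. 500 (1993); \emph{On the Archimedean theory of Rankin--Selberg convolutions for $\SO_{2l+1}\times\GL_n$}, Ann. Sci. \'ENS 28 (1995).
\bibitem[Su]{Su} T. Sugano, \emph{On holomorphic cusp forms on quaternion unitary groups of degree 2}, J. Fac. Sci. Univ. Tokyo 31 (1985).
\bibitem[Sw]{Sw} N. Sweeting, \emph{Kolyvagin's conjecture and patched Euler systems in anticyclotomic Iwasawa theory}, arXiv:2012.11771.
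\bibitem[TB]{TB} R. Takloo-Bighash, \emph{Spinor $L$-functions, theta correspondence, and Bessel coefficients}, arXiv:math/0407038.
\bibitem[Ta]{Ta} M. Tamiozzo, \emph{On the Bloch--Kato conjecture for Hilbert modular forms}, arXiv:1911.05019.
\bibitem[Te]{Te} U. Terstiege, \emph{Intersections of special cycles on the Shimura variety for $GU(1,2)$}, arXiv:1006.2106.
\bibitem[Va]{Va} Y. Varshavsky, \emph{$p$-adic uniformization of unitary Shimura varieties II}, J. Differential Geom. 49 (1998).
\bibitem[Vo]{Vo} I. Vollaard, \emph{The supersingular locus of the Shimura variety for $GU(1,s)$}, Canad. J. Math. 62 (2010).
\bibitem[Wa]{Wa} H. Wang, \emph{On the anticyclotomic Iwasawa main conjecture for Hilbert modular forms of parallel weights}, arXiv:1909.12374.
\bibitem[XZ]{XZ} L. Xiao, X. Zhu, \emph{Cycles on Shimura varieties via geometric Satake}, arXiv:1707.05700.
\bibitem[Ya]{Ya} S. Yamana, \emph{$L$-functions and theta correspondences}, Invent. Math. 196 (2014).

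\end{thebibliography}

\end{document}
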